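\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}[thm]{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Eh}{\mathbb{E}^h}
\newcommand{\sym}{\mathrm{sym}}

\begin{document}

\title[Central values and derivatives]{Gaussian distribution of central values
and derivatives of modular form $L$-functions in weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, on average over the weight, the central values of
level one modular $L$-functions of even sign carry at least half of the Gaussian
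mass predicted by Keating and Snaith, even in short intervals and for moderate
deviations. For the $j$th derivative the proportion is $1-O(j^{-2})$, in each
individual weight, which gives a complete central limit theorem at the central
point as $j$ grows. We also find the order of magnitude of the large deviations.
\end{abstract}

\maketitle

\section{Introduction}
Selberg showed that $\log|\zeta(\frac12+it)|$ is asymptotically normal, and
Keating and Snaith \cite{KS} conjectured a similar law for central values in
families of $L$-functions. There is a basic difference between the two problems.
A random $t$ is seldom very close to a zero, whereas nothing obvious prevents the
zeros of a family from collecting at the central point. For this reason the
unconditional results on the conjecture have been one-sided.

Hough \cite{H2} used his zero-density estimate \cite{H1} to bound
$\log L(\frac12;f)$ from above by an asymptotically normal quantity, as $f$ runs
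over the Hecke eigenforms of large weight $k$. Radziwi{\l}{\l} and Soundararajan
\cite{RS1} later derived such upper bounds from a twisted first moment. In the
opposite direction they proved \cite{RS2}, assuming the Riemann Hypothesis for
the family, that a positive proportion of the Gaussian mass is attained; see also
Lesesvre and Suriajaya \cite{LS}. Bui, Evans, Lester and Pratt \cite{BELP} have
limit theorems in which the family is weighted by mollified central values. Very
recently Xue \cite{X} used congruences modulo $2$ to show that, when $4\mid k$,
at most $O(\sqrt k)$ of the values $L(\frac12;f)$ vanish. That method does not
determine how large they are.

Here we give unconditional bounds in both directions, for the values and for all
their derivatives. Let $H_k$ be the set of normalized Hecke cusp forms of weight
$k$ for $SL_2(\mathbb Z)$, and let $L(s;f)=\sum\lambda_f(n)n^{-s}$, where
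$|\lambda_f(p)|\le2$. Put
\[
\xi(\alpha;f)=q_k(\alpha)L(\tfrac12+\alpha;f),\qquad
q_k(\alpha)=(2\pi)^{-\alpha}\frac{\Gamma(k/2+\alpha)}{\Gamma(k/2)},
\]
so that $\xi(\alpha;f)=i^k\xi(-\alpha;f)$. Fix an integer $j\geq0$. We consider
only weights $k\equiv2j\bmod4$, since otherwise $\xi^{(j)}(0;f)=0$. For $j=0$ and
$j=1$ the number $\xi^{(j)}(0;f)$ is then $L(\frac12;f)$ and $L'(\frac12;f)$.

The \emph{single family} is $H_K$, and the \emph{averaged family} is the union of
the $H_k$ with $K<k\le2K$. Write $\bP$ for the uniform probability measure on
either one. Set $\cL=\log\log K$ and
\[
Z_j(f)=\log|\xi^{(j)}(0;f)|-(j-\tfrac12)\cL\ \in[-\infty,\infty).
\]
The expected density and upper tail of $Z_j$ are
\[
\varphi(U)=\frac{e^{-U^2/2\cL}}{\sqrt{2\pi\cL}},\qquad
\Psi(V)=\int_V^\infty\varphi(U)\,dU.
\]

\begin{mainthm}\label{main}
Let $K\to\infty$. If $V_1,V_2=o(\cL)$ and $V_2-V_1\to\infty$, however slowly, then
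\begin{equation}\label{lower}
\bP(V_1\le Z_j\le V_2)\ge(\varpi_j-o(1))\int_{V_1}^{V_2}\varphi(U)\,dU.
\end{equation}
If $0\le V=o(\cL)$, then
\begin{equation}\label{upper}
\bP(Z_j\ge V)\le(1+o(1))\Psi(V).
\end{equation}
The constants $\varpi_j>0$ are defined in \eqref{varpi}. For the averaged family
$\varpi_0=\frac12$ and $\varpi_1=\frac78$. For the single family
$\varpi_0=\frac15$ and $\varpi_1=\frac{61}{125}$. For both,
$\varpi_j\ge1-(1+o(1))/(16j^2)$ as $j\to\infty$.
\end{mainthm}

\begin{cor}\label{clt}
There is a function $J_0(K)\to\infty$ with the following property. If
$j=j(K)\to\infty$ and $j\le J_0(K)$, then in either family $Z_j/\sqrt{\cL}$
converges in distribution to a standard Gaussian.
\end{cor}

As far as we know, this is the first unconditional, unweighted and two-sided
limit theorem of this kind at the central point of a family of fixed degree. We
do not prove the Keating--Snaith conjecture itself, which asks for the proportion
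$1$ when $j=0$.

Our second result concerns deviations of the size of the variance.

\begin{thm}\label{large}
Fix $j\geq 0$ and $A\ge2$. There is a constant $h_0$ such that, in either family
and for all large $K$,
\begin{align}
\bP(|Z_j-V|\le h_0)&\gg\varphi(V) &&(|V|\le A\cL),\label{local}\\
\bP(Z_j\ge V)&\asymp\Psi(V)&&(0\le V\le(2-A^{-1})\cL).\label{tail}
\end{align}
\end{thm}
\noindent For example, every large $k$ divisible by $4$ satisfies
\[
\#\{f\in H_k:|L(\tfrac12;f)|\ge1\}\asymp
\frac{k}{(\log k)^{1/8}\sqrt{\log\log k}}.
\]

The numbers $\varpi_j$ are the proportions of non-vanishing given by the
mollifier method. In that role $\frac12$ is due to Iwaniec and Sarnak \cite{IS}
and $\frac15$ to Balkanova and Frolenkov \cite{BF}. For derivatives see Kowalski,
Michel and VanderKam \cite{KM,KMV} in the level aspect, following Conrey
\cite{Co}, and Jobrack \cite{Jo} for a single weight. Radziwi{\l}{\l} and
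Soundararajan announce in \cite{RS2} a refinement of the mollifier method towards
the Keating--Snaith conjecture. Thus \eqref{lower} for fixed intervals on the
scale $\sqrt{\cL}$ is anticipated by them, although we know of no published
proof. Large deviation bounds of Gaussian order are due to Arguin and Bailey
\cite{AB1,AB2} for $\zeta$, and upper bounds in two other families to Arguin and
Creighton \cite{AC} and Creighton \cite{Cr}.

The main device in our proof is a non-negative Dirichlet polynomial, of length a
very small power of $K$, which confines $\sum_p\lambda_f(p)/\sqrt p$ to a bounded
interval at a prescribed place. A mollifier of essentially full length works just
as well in the presence of this weight as without it.

\section{Outline of proof}
Let $\sum^h$ denote summation over $H_k$ with the harmonic weights
\[
w_f=\frac{12\zeta(2)}{(k-1)L(1,\sym^2f)}.
\]
For the single family put $\Eh=\sum^h_{f\in H_K}$ and $\Delta_0=\frac14$. For the
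averaged family put $\Delta_0=1$, fix a non-zero $\Phi\ge0$ in
$C_c^\infty(0,\infty)$, and let $\Eh$ be the mean of $\sum^h_{f\in H_k}$ over
$k\equiv2j\bmod4$ with weights proportional to $\Phi(k/K)$. Define
\[
S(f)=\sum_{\substack{n\le\exp(\cL^6)\\p\mid n\Rightarrow p\le\exp(\cL^2)}}
\frac{\lambda_f(n^2)}{n},\qquad \bQ(\mathcal A)=\Eh[S\,1_{\mathcal A}].
\]
We will see that $S>0$ and that the measure $\bQ$ is close to $\bP$. From now on
$Z=Z_j$. Both theorems rest on the following statement, in which $\Sigma$ will be
a sum over primes.

\begin{prp}\label{key}
Fix $A\ge2$ and $\epsilon>0$. There exist $h>0$ and bounded functions
$\psi_\pm\ge0$, supported in $[-h,h]$ and with $|\int\psi_\pm-1|\le\epsilon$, and
for each large $K$ there exist a real function $\Sigma(f)$ and a set of forms
$\cG$, with the following properties. For $|U|\le A\cL$,
\begin{align}
\int_{\{|Z-\Sigma|\le h\}}\psi_+(\Sigma-U)\,d\bQ
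&\ge(\varpi_j-\epsilon)e^{-2h|U|/\cL}\varphi(U),\label{k1}\\
\int_{\cG}\psi_-(\Sigma-U)\,d\bQ&\le(1+\epsilon)e^{2h|U|/\cL}\varphi(U).\label{k2}
\end{align}
For $0\le V\le(2-A^{-1})\cL$, the set $\cG(V)=\cG\cap\{\Sigma\ge V-h\}$ satisfies
\begin{equation}\label{k3}
\bQ(\cG(V))\ll_{A,\epsilon}\Psi(V),\qquad
\bQ(\{Z\ge V\}\setminus\cG(V))\le\epsilon\Psi(V).
\end{equation}
\end{prp}

We first deduce the theorems with $\bQ$ in place of $\bP$. A form which
contributes to \eqref{k1} has $|Z-U|\le2h$. With $\epsilon=\varpi_j/2$ this gives
\eqref{local}. Summing \eqref{local} over disjoint intervals gives the lower
bound in \eqref{tail}, and the upper bound follows from \eqref{k3}.

To obtain \eqref{lower}, integrate \eqref{k1} over $V_1+2h\le U\le V_2-2h$. The
left side becomes at most $(1+\epsilon)\bQ(V_1\le Z\le V_2)$. On $[V_1,V_2]$ we
have $\varphi'/\varphi=o(1)$, so shortening the interval by $4h$ changes
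$\int\varphi$ by a factor $1+o(1)$. Now let $\epsilon\to0$.

For \eqref{upper} it suffices, by \eqref{k3}, to bound $\bQ(\cG(V))$. Put
$V'=V+\cL^{3/4}$. Then $\bQ(\cG(V'))\ll\Psi(V')=o(\Psi(V))$, while integration of
\eqref{k2} over $V-2h\le U\le V'$ gives
\[
(1-\epsilon)\bQ(\cG(V)\setminus\cG(V'))\le(1+\epsilon+o(1))\Psi(V).
\]

Finally, apply \eqref{lower} on both sides of a given point. It shows that the
distribution function of $Z_j/\sqrt\cL$ is uniformly within $1-\varpi_j+1/j$ of
the Gaussian one as soon as $K$ exceeds some $K_j$. Choosing $J_0(K)$ so that
$K>K_j$ for all $1\le j\le J_0(K)$ proves Corollary \ref{clt}.

There remain three steps. We evaluate the twisted moments in Section
\ref{twisted}, prove Proposition \ref{key} in Section \ref{moll}, and pass from
$\bQ$ to $\bP$ in Section \ref{remove}.

\section{Some lemmas}
The Petersson formula \cite[Ch.~14]{IK} and the bound
$|J_{k-1}(x)|\le(x/2)^{k-1}/(k-1)!$ give the following.

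\begin{lem}\label{pet}
If $4\pi\sqrt{mn}\le k/10$, then
$\sum^h_{f\in H_k}\lambda_f(m)\lambda_f(n)=\delta_{m=n}+O(e^{-k})$.
\end{lem}

Next we quote an exact formula of Kuznetsov. Write $\kappa=k/2$ and
$\tau_v(n)=\sum_{ab=n}(a/b)^v$, let $F$ be the Gauss hypergeometric function, and
set
\begin{align*}
\cJ_v(x)&=\frac{\Gamma(\kappa-u+v)\,x^v}{\Gamma(1+2v)\Gamma(\kappa+u-v)}
F(\kappa-u+v,1-\kappa-u+v;1+2v;x),\\
\cK(x)&=\frac{\Gamma(\kappa-u+v)\Gamma(\kappa-u-v)\,x^\kappa}
{\Gamma(2\kappa)(1-x)^{u}}F(\kappa-u+v,\kappa-u-v;2\kappa;x),\\
T_\ell(\alpha_1,\alpha_2)&=q_k(\alpha_1)q_k(\alpha_2)\zeta(1+\alpha_1+\alpha_2)
\sum_{ab=\ell}a^{-1/2-\alpha_1}b^{-1/2-\alpha_2}.
\end{align*}

\begin{lem}\label{kuz}
Let $0<|u|,|v|<\frac1{10}$, $\alpha_1=u+v$ and $\alpha_2=u-v$. Then
\begin{align*}
{\sum_{f\in H_k}}^h\lambda_f(\ell)\xi(\alpha_1;f)\xi(\alpha_2;f)
={}&\sum_{e_1,e_2=\pm1}(e_1e_2)^\kappa T_\ell(e_1\alpha_1,e_2\alpha_2)\\
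&+\frac{(2\pi)^{2u}q_k(\alpha_1)q_k(\alpha_2)}{\sqrt\ell}
(\mathcal E_1+\mathcal E_2),
\end{align*}
where
\begin{align*}
\mathcal E_1&=\frac{(-1)^{\kappa}\pi}{\sin\pi v}\sum_{1\le n<\ell}
\frac{\tau_v(n)\tau_u(\ell-n)}{(1-n/\ell)^{u}}
\bigl(\cJ_{-v}(n/\ell)-\cJ_v(n/\ell)\bigr),\\
\mathcal E_2&=2\cos\pi u\sum_{n>\ell}\tau_v(n)\tau_u(n-\ell)\cK(\ell/n)
+2\cos\pi v\sum_{n\ge1}\tau_v(n)\tau_u(n+\ell)\cK(-\ell/n).
\end{align*}
\end{lem}
\begin{proof}
This is \cite[Theorem 4.2]{BF}, multiplied by $q_k(\alpha_1)q_k(\alpha_2)$ and
continued analytically in $v$.
\end{proof}

\subsection{The random model}
Let $X_p$ be independent random variables with the Sato--Tate law on $[-2,2]$,
and let $E$ denote expectation. Let $X(n)$ be the polynomial in the $X_p$ which
expresses $\lambda_f(n)$ in terms of the $\lambda_f(p)$. The $X(n)$ are an
orthonormal basis for the polynomials. For $D=\sum d_\ell X(\ell)$ we put
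$\|D\|=\sum|d_\ell|\ell^{-1/2}$ and call the largest $\ell$ that occurs the
\emph{length} of $D$. We regard $D$ as a function of $f$ by substituting
$X_p=\lambda_f(p)$.

Put $L_p(\alpha)=(1-X_pp^{-1/2-\alpha}+p^{-1-2\alpha})^{-1}$ and
\[
\rho_{0,p}=1,\qquad\rho_{1,p}=L_p(\alpha_1),\qquad
\rho_{2,p}=(1-p^{-1-\alpha_1-\alpha_2})L_p(\alpha_1)L_p(\alpha_2).
\]
By the Hecke relations, the coefficient of $X(\ell)$, $\ell=p^n$, in
$\rho_{\nu,p}$ is
\begin{equation}\label{coeff}
\delta_{\ell=1},\qquad\ell^{-1/2-\alpha_1},\qquad
\sum_{ab=\ell}a^{-1/2-\alpha_1}b^{-1/2-\alpha_2}
\end{equation}
for $\nu=0,1,2$ respectively. Define $E_\nu[D]=E[D\prod_p\rho_{\nu,p}]$, the
product being over any finite set containing the primes on which $D$ depends.
Then $E_\nu[X(\ell)]$ is given by \eqref{coeff} for every $\ell$, and $E_\nu$ is
multiplicative on functions of disjoint sets of primes.

\begin{lem}\label{Slem}
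Let $\sigma_p=\sum_{n\geq0} X(p^{2n})p^{-n}$. Uniformly for $X_p\in[-2,2]$,
\[
S=\bigl(1+O(e^{-\cL^4/2})\bigr)\prod_{p\le\exp(\cL^2)}\sigma_p>0.
\]
\end{lem}
\begin{proof}
If $X_p=2\cos\theta$ then $\sigma_p=(1+1/p)|1-e^{2i\theta}/p|^{-2}$, so the
product is at least $\cL^{-O(1)}$. Rankin's trick with exponent $\cL^{-2}$ bounds
its terms with $n>\exp(\cL^6)$ by $e^{-\cL^4}\cL^{O(1)}$.
\end{proof}

\section{Twisted moments}\label{twisted}
Henceforth $\alpha_n=\beta_n/\log K$, with $|\beta_1|=\frac12$ and
$|\beta_2|=\frac14$. Write
\[
\langle G\rangle=\frac{j!}{2\pi i}\oint G\,\frac{d\beta_1}{\beta_1^{j+1}},
\]
and let $\langle\!\langle G\rangle\!\rangle$ be the same operation in both
variables. Put
\[
\Xi=\langle\xi(\alpha_1;f)\rangle=\frac{\xi^{(j)}(0;f)}{(\log K)^j},
\qquad\text{so that}\qquad Z=\log|\Xi|+\tfrac12\cL.
\]

\begin{prp}\label{moments}
Let $0<\Delta<\Delta_0$. There is a $\delta>0$ such that, with errors
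$O(K^{-\delta}\|D\|)$,
\[
\Eh[D]=E_0[D],\quad\Eh[\Xi D]=2\langle Q_1E_1[D]\rangle,\quad
\Eh[\Xi^2D]=4\log K\,\langle\!\langle Q_2E_2[D]\rangle\!\rangle.
\]
Here $D$ has length at most $K^\Delta$ in the second formula and at most
$K^{2\Delta}$ in the others. The functions $Q_1,Q_2$ do not depend on $D$, and
uniformly on the circles $Q_1\sim e^{\beta_1}$ and
$Q_2\sim e^{\beta_1+\beta_2}/(\beta_1+\beta_2)$.
\end{prp}

\begin{proof}
We may take $D=X(\ell)$. The first formula is Lemma \ref{pet}. For the second,
Hecke's integral gives
\[
\xi(\alpha;f)=\sum_{e=\pm1}e^\kappa\sum_n\frac{\lambda_f(n)}{\sqrt n}
\frac{\Gamma(\kappa+e\alpha,2\pi n)}{(2\pi n)^{e\alpha}\Gamma(\kappa)}.
\]
The terms $n>k$ are exponentially small, and Lemma \ref{pet} selects $n=\ell$
among the others. Since $\ell=o(k)$, the incomplete Gamma function may then be
completed. As $\kappa\equiv j\bmod2$, the two signs contribute equally to
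$\langle\cdot\rangle$. This gives the formula with $Q_1$ the mean of
$q_k(\alpha_1)$ over $k$. Likewise the four main terms of Lemma \ref{kuz} give
the third formula, provided that $\mathcal E_1$ and $\mathcal E_2$ contribute
$O(K^{-\delta}\ell^{-1/2})$. Note that $|u|,|v|\asymp1/\log K$.

By Euler's integral, $\cK(x)$ equals
\[
\frac{\Gamma(\kappa-u+v)}{\Gamma(\kappa+u+v)(1-x)^{u}}\int_0^1
\Bigl(\frac{xt(1-t)}{1-xt}\Bigr)^{\kappa}
\frac{(1-t)^{u+v-1}(1-xt)^{u-v}}{t^{u+v+1}}\,dt.
\]
When $x=\ell/(\ell+m)$ or $x=-\ell/m$, the quantity raised to the power $\kappa$
is at most $(\sqrt{1+m/\ell}+\sqrt{m/\ell})^{-2}$ in absolute value. Hence
$\cK(x)\ll(mK)^{O(1)}(1+\sqrt{m/\ell})^{-\kappa}$. Since
$\kappa/\sqrt\ell\gg K^{1-\Delta}$, the sum $\mathcal E_2$ is negligible, that
is, smaller than any power of $K$.

In $\mathcal E_1$ we have $x=n/\ell$, so that $x,1-x\ge1/\ell$. It suffices to
treat $\cJ_v$. For fixed $\sigma\le-\frac14$,
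\[
\cJ_v(x)=\frac1{2\pi i}\int_{(\sigma)}
\frac{\Gamma(v-w)\Gamma(\kappa-u+w)}{\Gamma(1+v+w)\Gamma(\kappa+u-w)}x^w\,dw.
\]
The integral converges conditionally, and closing the contour to the right
recovers the hypergeometric series. By Stirling's formula, for $w=\sigma+it$ and
$|t|\ge1$ the integrand is
\[
a(t,\kappa)\,x^\sigma|t|^{-2\sigma-1}(\kappa^2+t^2)^{\sigma-u}e^{i\Theta},
\qquad\Theta=t\log\frac{x(\kappa^2+t^2)}{t^2}+2\kappa\arctan\frac t\kappa,
\]
where $(t\partial_t)^m(\kappa\partial_\kappa)^na\ll_{m,n}1$. We have
\[
\Theta_t=\log\frac{x(\kappa^2+t^2)}{t^2},\qquad
\Theta_{tt}=\frac{-2\kappa^2}{t(\kappa^2+t^2)},\qquad
\Theta_\kappa=2\arctan\frac t\kappa.
\]

\emph{The single family.} Take $\sigma=-\frac14$ and $T_0=4\kappa/\sqrt{1-x}$.
The range $|t|\le1$ gives $O(x^{-1/4}\kappa^{-1/2})$. By the second derivative
test, a dyadic range $|t|\asymp T\le T_0$ gives
$O(x^{-1/4}(\kappa+T)^{1/2}/\kappa)$. For $|t|>T_0$ we have $|\Theta_t|\gg1-x$,
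and the first derivative test gives $O(x^{-1/4}T_0^{-1}(1-x)^{-1})$ in total.
Therefore
\[
\cJ_v(x)\ll K^{-1/2}(x(1-x))^{-1/4}\log K.
\]
It follows that $\mathcal E_1\ll\ell K^{-1/2+o(1)}$, which suffices because
$2\Delta<\frac12$.

\emph{The averaged family.} Put $\eta=(1-\Delta)/2$, so that
$x,1-x\ge K^{4\eta-2}$. We must sum $\cJ_v(x)$ against a smooth weight over
$\kappa\asymp K$ in a class modulo $2$. Take $\sigma=-B$ with $B$ large, and
divide the integral smoothly at $|t|\asymp K^\eta$ and $|t|\asymp K^{2-\eta}$.
In the first range the integrand is $O(K^{-2\eta B})$. In the second, the
distance $d$ from $\Theta_\kappa$ to $\pi\mathbb Z$ satisfies
$d\asymp\min(|t|/K,K/|t|)\gg K^{\eta-1}$, and
$\partial_\kappa^{n}\Theta_\kappa\ll_n dK^{-n}$. So the sum over $\kappa$ is
negligible, by Poisson summation and repeated integration by parts. In the third
range $\kappa^2/t^2=o(1-x)$. Thus
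$|t\Theta_t|\gg|t|K^{4\eta-2}\gg K^{3\eta}$ and
$t^n\partial_t^n\Theta_t\ll_n|\Theta_t|$, and repeated integration by parts in
$t$ shows that this range is negligible too. As $B$ is arbitrary, the mean of the
terms $\mathcal E_1$ is negligible.
\end{proof}

\section{Mollification}\label{moll}
Fix $A\geq2$, a number $\Delta<\Delta_0$, and a real function
$g\in C_c^\infty(-\infty,\Delta)$ with $jg(0)\neq g'(0)$. Let $\omega$ be a large
even integer, and let $K$ be large in terms of $\omega$. Implied constants may
depend on $j,A,\Delta,g,\Phi$, but not on $\omega$.

\subsection{The small primes}
We use truncated exponentials on a sequence of blocks of primes, as in
\cite{Ha,RS1}. Let $m_r=2^{J-r}\omega$ for $1\le r\le J$, where $J$ is chosen so
that $\cL^3\le m_1<2\cL^3$. Put $y_0=\omega$, $y_r=K^{1/m_r^2}$, and
\[
P_r=\sum_{y_{r-1}<p\le y_r}\frac{X_p}{\sqrt p},\quad
\Sigma_r=\sum_{n\le r}P_n,\quad
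\cL_r=\sum_{\omega<p\le y_r}\frac1p,\quad
\Pi_r=\prod_{p\le y_r}\Bigl(1-\frac1p\Bigr).
\]
By Mertens' estimates,
\begin{equation}\label{mertens}
\cL_r=\cL-2\log m_r-\log\log\omega+O(1),\qquad\Pi_r\log K\asymp m_r^2.
\end{equation}
With $e_m(x)=\sum_{0\le n\le m}x^n/n!$, define the polynomials
\begin{gather*}
N_r(z)=\prod_{n\le r}e_{m_n}(zP_n),\qquad B_r=(P_r/m_r^{3/4})^{m_r},\\
R_r=e^{\cL_r/2}N_r(-1)\prod_{p\le\omega}L_p(0)^{-1}.
\end{gather*}
Here $R_r$ is a short mollifier, and $B_r\geq0$ detects an unusually large block.

\begin{lem}\label{small}
Let $|z|,|z'|\le2A$ and $\nu\in\{0,1,2\}$. Put $\Pi_{r,\nu}=\Pi_r$ if $\nu=2$,
and $\Pi_{r,\nu}=1$ otherwise. Then
\[
E_\nu[SR_r^\nu N_r(z)N_r(z')]
=\Pi_{r,\nu}\,e^{(z+z')^2\cL_r/2}\bigl(1+O(\omega^{-1/2})\bigr).
\]
If one of the $B_n$ is inserted on the left, the same formula holds with the last
factor replaced by $O(e^{-m_n})$.
\end{lem}

\begin{proof}
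Consider a block, with sum $P$, parameter $m$, and $w=\sum1/p$. We have $w\ll1$
except in the first block, where $w\le\cL\le m^{1/3}$. Hoeffding's inequality
gives $E[e^{tP}]\le e^{2t^2w}$ for real $t$, and hence
$E[P^{2n}]\le(O(nw))^n$. Also $E[|\rho_{\nu,p}|^4]$ and
$E[|\rho_{\nu,p}\sigma_p|^4]$ are $1+O(1/p)$.

Since $|e_m(x)|\le e^{|x|}$, the integrand in the lemma has absolute mean
$e^{O(\cL)}$. The main term is at least $e^{-O(\cL)}$ in size. By Lemma
\ref{Slem} we may therefore replace $S$ by $\prod\sigma_p$, and then the
expectation factors over the blocks.

We have $|e_m(x)-e^x|\le e^{|x|}|x|^m/m!$. By H\"older's inequality, replacing
the truncated exponentials in one block by exponentials changes the factor of
that block by at most
\[
e^{O(w+1)}(O(w/m))^{m/2}\le e^{-2m}.
\]
If $B_n$ is inserted in the block, the whole factor is at most
\[
e^{O(w+1)}(O(w/\sqrt m))^{m/2}\le e^{-2m}.
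\]
For $\omega<p\le y_r$ we expand to second order, using $E[X_p]=0$ and
$E[X_p^2]=1$. With or without a factor $\sigma_p$, the result is
\[
E\bigl[\rho_{\nu,p}e^{(z+z'-\nu)X_p/\sqrt p}\bigr]
=\exp\Bigl(\frac{(z+z')^2-\nu^2}{2p}
+O\Bigl(\frac1{p^{3/2}}+\frac{\log p}{p\log K}\Bigr)\Bigr).
\]
In particular the factor of a block is $\exp(O(w+1))$ after the replacement, so
each bound $e^{-2m}$ above is at most $e^{-m}$ times its size. The primes
$p\le\omega$ together contribute $1+o(1)$, multiplied by
$\prod_{p\le\omega}(1-1/p)$ when $\nu=2$. Taking the product and including
$e^{\nu\cL_r/2}$ proves the lemma.
\end{proof}

\subsection{The large primes}
Let $y=y_J=K^{1/\omega^2}$ and $\theta=\Pi_J\log K\asymp\omega^2$. The long
mollifier is
\[
M=\theta\sum_{p\mid n\Rightarrow p>y}\frac{\mu(n)X(n)}{\sqrt n}\,
g\Bigl(\frac{\log n}{\log K}\Bigr).
\]

\begin{lem}\label{long}
We have $E_0[M^2]\ll\omega^6$ and
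\begin{align*}
E_1[M]&=\beta_1g(0)-g'(0)+O(\omega^{-1}),\\
\theta E_2[M^2]&=\int_0^\infty
\bigl(g''-(\beta_1+\beta_2)g'+\beta_1\beta_2g\bigr)^2dx+O(\omega^{-1}).
\end{align*}
\end{lem}

\begin{proof}
For $\Re b\ge\frac12$ let $\zeta_y(b)=\prod_{p>y}(1-p^{-1-b/\log K})^{-1}$.
Comparison with $\zeta(1+b/\log K)$ gives
\begin{equation}\label{zy}
\zeta_y(b)=\frac\theta b\bigl(1+O(|b|\omega^{-2})\bigr)\qquad(|b|\le5\omega).
\end{equation}
For all such $b$, large or small, $|\zeta_y(b)|^{\pm1}\le\zeta_y(\frac12)\ll\omega^2$.
The first claim follows from $E_0[M^2]\ll\theta^2\zeta_y(1)$.

As in \cite[Appendix D]{GT}, write $g(x)=\int\tilde g(t)e^{-bx}dt$, where
$b=1+it$ and $\tilde g$ is a Schwartz function. By \eqref{coeff},
\begin{align*}
E_1[M]&=\theta\int\frac{\tilde g(t)\,dt}{\zeta_y(b+\beta_1)},\\
\theta E_2[M^2]&=\theta^3\iint\tilde g(t)\tilde g(t')
\frac{\zeta_y(b+b')\,(1+O(1/y))}
{\prod_{n=1,2}\zeta_y(b+\beta_n)\zeta_y(b'+\beta_n)}\,dt\,dt'.
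\end{align*}
The decay of $\tilde g$ allows us to restrict to $|t|,|t'|\le\omega$, to insert
\eqref{zy}, and to restore the full range. The powers of $\theta$ cancel.
Multiplication by $b$ corresponds to $-d/dx$, and
$(b+b')^{-1}=\int_0^\infty e^{-(b+b')x}dx$, which gives the stated formulas.
\end{proof}

Let $c_1$ and $c_2$ be the results of applying
$2\langle e^{\beta_1}\,\cdot\,\rangle$ and
$4\langle\!\langle e^{\beta_1+\beta_2}(\beta_1+\beta_2)^{-1}\,\cdot\,\rangle\!\rangle$
to these two main terms, and let $c_0=1$. Then $c_1=2(jg(0)-g'(0))$. Integration
by parts turns the integral in Lemma \ref{long} into
\[
(\beta_1+\beta_2)\prod_{n=1,2}(\beta_ng(0)-g'(0))
+\int_0^\infty(g''-\beta_1^2g)(g''-\beta_2^2g)\,dx.
\]
The first term contributes $c_1^2$ to $c_2$. For the second, use
$e^\beta/\beta=\int_0^1e^{\beta t}dt+1/\beta$ with $\beta=\beta_1+\beta_2$. The
part $1/\beta$ contributes nothing, as we see by changing the signs of both
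variables. Hence
\[
c_2=c_1^2+4\int_0^1\!\!\int_0^\infty
\bigl(t^jg''(x)-j(j-1)t^{j-2}g(x)\bigr)^2dx\,dt.
\]
We define
\begin{equation}\label{varpi}
\varpi_j=\sup\,c_1^2/c_2,
\end{equation}
the supremum being over $\Delta<\Delta_0$ and $g$ as above.

Since $-g'(0)=\int_0^\infty g''$ and $g(0)-g'(0)=\int_0^\infty(1+x)g''$, the
Cauchy--Schwarz inequality and its case of equality give
\[
\varpi_0=1-(1+\Delta_0)^{-1},\qquad\varpi_1=1-(1+\Delta_0)^{-3}.
\]
For large $j$ let $g$ be $e^{-jx}$ times a fixed cut-off equal to $1$ near $0$.
Then $c_1=4j$, and up to an exponentially small error the double integral is
\[
\frac j2\Bigl(\frac1{4(2j+1)}+\frac1{2(2j-1)}+\frac1{4(2j-3)}\Bigr)\sim\frac14.
\]
This verifies the values stated in Main Theorem \ref{main}.

\subsection{The localizing weight}
Fix an even smooth function $\chi\ge0$, supported in $[-1,1]$, such that
$\hat\chi(x)=\int\chi(t)e^{itx}dt$ satisfies $\int\hat\chi^2=2\pi\int\chi^2=1$.
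Note that $\hat\chi(x)\gg1$ for $|x|\le1$. For real $s$ and $U$ with $|s|\le2A$,
put
\[
W_r(U)=\Bigl|\int\chi(t)e^{-itU}N_r(s/2+it)\,dt\Bigr|^2.
\]
This is a non-negative polynomial. On opening the square, Lemma \ref{small} leads
to the integral
\[
e^{s^2\cL_r/2}\iint\chi(t)\chi(t')\,e^{i(t+t')(s\cL_r-U)}
e^{-(t+t')^2\cL_r/2}\,dt\,dt'.
\]
When $U=s\cL_r$ the integrand is non-negative, and the value is
\[
\cW_r\sim\frac{e^{s^2\cL_r/2}}{\sqrt{2\pi\cL_r}}.
\]
For every $U$, the same number $\cW_r$ results from taking absolute values inside.

\begin{lem}\label{weighted}
Uniformly in $s$, $U$ and $r$,
\begin{equation}\label{w1}
\Eh[SW_r(U)]\le(1+O(\omega^{-1/2}))\cW_r,\qquad
\Eh[SW_r(U)(\Xi R_r)^2]\ll m_r^2\cW_r.
\end{equation}
Inserting $B_n$ multiplies these bounds by $O(e^{-m_n})$, and also
$\Eh[SB_1]\ll e^{-m_1}$. If $U=s\cL_J$, then
$\Eh[SW_J(U)M^2]\ll\omega^6\cW_J$ and
\begin{equation}\label{w2}
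\Eh[SW_J(U)(\Xi R_JM)^\nu]=(c_\nu+O(\omega^{-1/2}))\cW_J\qquad(\nu=0,1,2).
\end{equation}
\end{lem}

\begin{proof}
We have $\prod_ry_r^{m_r}\le K^{2/\omega}$, so any bounded number of factors
$S,N_r,R_r,B_n$ have a product of length $K^{O(1/\omega)}$. Its norm is also
$K^{O(1/\omega)}$. Indeed, monomials in the $X_p$ have non-negative coefficients
in the basis $X(\ell)$, so we may bound the norm by taking absolute values of all
coefficients and setting $X_p=2$. The polynomial $M$ involves different primes.
Its length is at most $K^{\Delta'}$ with $\Delta'<\Delta$ depending only on $g$,
and $\|M\|,\|M^2\|\le K^{o(1)}$. Thus for large $\omega$, Proposition
\ref{moments} applies with error $O(K^{-\delta/2})$, which is far smaller than
$e^{-m_1}\cW_r$. Each $E_\nu$ factors into the part $p\le y$, given by Lemma
\ref{small}, and the part $p>y$, given by Lemma \ref{long}. The claims follow,
using \eqref{mertens}.
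\end{proof}

Let $\cG_r$ be the set of forms with $|P_n|\le m_n^{3/4}$ for all $n\le r$. On
$\cG_r$ we have $N_r(z)=e^{z\Sigma_r}(1+\eta(z))$, where $\eta$ is entire and is
$O(e^{-\omega})$ for $|z|\le3A$. By Cauchy's estimate $\eta'(s/2+it)\ll e^{-\omega}$
for $|t|\le1$. One integration by parts in $t$ then shows that, on $\cG_r$,
\begin{equation}\label{point}
W_r(U)=e^{s\Sigma_r}\Bigl(\hat\chi(\Sigma_r-U)^2
+O\Bigl(\frac{e^{-\omega}}{1+(\Sigma_r-U)^2}\Bigr)\Bigr).
\end{equation}
Also, by \eqref{mertens} and the definition of $R_r$, on $\cG_r$ we have
\begin{equation}\label{Zform}
Z=\Sigma_r+\log|\Xi R_r|+\log m_r+O(\sqrt\omega).
\end{equation}

\subsection{Proof of Proposition \ref{key}}
Choose $\Delta$ and $g$ with $c_1^2/c_2>\varpi_j-\epsilon/2$. For sufficiently
large $\omega$ we take $h=\omega$, $\Sigma=\Sigma_J$, $\cG=\cG_J$ and
\[
\psi_\pm(x)=\max(\hat\chi(x)^2\pm\omega^{-2},0)\,1_{|x|\le\omega}.
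\]
Then $\int\psi_\pm=1+O(1/\omega)$.

Let $|U|\le A\cL$ and $s=U/\cL_J$. On $\cG\cap\{|\Sigma-U|\le\omega\}$, formula
\eqref{point} gives
\begin{equation}\label{sandwich}
e^{-\omega|s|}\psi_-(\Sigma-U)\le e^{-sU}W_J(U)\le e^{\omega|s|}\psi_+(\Sigma-U).
\end{equation}
By \eqref{mertens},
\begin{equation}\label{gauss}
e^{-sU}\cW_J=(1+o(1))e^{O(|s|\log\omega)}\varphi(U).
\end{equation}
The left inequality in \eqref{sandwich}, together with \eqref{w1}, proves
\eqref{k2}.

For \eqref{k1}, let $\bQ_U$ be the probability measure proportional to
$W_J(U)\bQ$, and put $Y=\Xi R_J$. By \eqref{w2} and the Cauchy--Schwarz inequality,
\[
\bQ_U(|YM|\ge\omega^{-1})\ge c_1^2/c_2-O(\omega^{-1/2}).
\]
We remove four sets from this event, each of $\bQ_U$-measure $O(1/\omega)$ by
Lemma \ref{weighted}. The first two are $\{|M|>\omega^4\}$ and
$\{|Y|>\omega^2\}$. The third is the complement of $\cG$, on which
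$\sum_nB_n\ge1$. The fourth is $\cG\cap\{|\Sigma-U|>\omega\}$, on which
\eqref{point} gives
\[
W_J(U)\ll\sum_{|n|\ge\omega}n^{-2}W_J(U+n),
\]
with the same $s$ throughout. On what remains we have
$\omega^{-5}\le|Y|\le\omega^2$, so $|Z-\Sigma|\le\omega$ by \eqref{Zform}. The
right inequality in \eqref{sandwich} holds there, and with \eqref{gauss} and the
case $\nu=0$ of \eqref{w2} it gives \eqref{k1}.

Finally let $0\le V\le(2-A^{-1})\cL$, and now take $s=\max(V,\sqrt\cL)/\cL$.
Since $\cL_r\le\cL$ and $\cL_r\sim\cL$, we have
\[
e^{-sV}\cW_r\ll s\Psi(V)\qquad(1\le r\le J).
\]
The complement of $\cG_1$ has $\bQ$-measure $O(e^{-\cL^3})=o(\Psi(V))$. Partition
$\cG_1$ into $\mathcal D_J=\cG$ and the sets $\mathcal D_r=\cG_r\setminus\cG_{r+1}$
for $r<J$. On the latter, $B_{r+1}\ge1$. Put $\epsilon_J=1$ and
$\epsilon_r=e^{-m_{r+1}}$ for $r<J$. For $n\in\mathbb Z$ let $\mathcal D_{r,n}$
be the part of $\mathcal D_r$ where $n\le\Sigma_r-V<n+1$.

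On $\mathcal D_{r,n}$ we have $W_r(V+n)\gg e^{s(V+n)}$. If in addition $Z\ge V$,
then \eqref{Zform} gives $|\Xi R_r|\ge m_r^{-1}e^{-n-O(\sqrt\omega)}$. The two
bounds in \eqref{w1}, with $B_{r+1}$ inserted when $r<J$, therefore yield
\begin{align*}
\bQ(\mathcal D_{r,n})&\ll\epsilon_r\,se^{-sn}\Psi(V),\\
\bQ(\mathcal D_{r,n}\cap\{Z\ge V\})
&\ll\epsilon_r\,m_r^4e^{O(\sqrt\omega)}e^{(2-s)n}\Psi(V).
\end{align*}
Summing the first bound over $n\ge-\omega$, with $r=J$, gives the first half of
\eqref{k3}. For the second half, use the first bound when $n\ge0$ and the second
when $n<0$, recalling that $2-s\ge1/A$. We must sum over $r=J$, $n<-\omega$, and
over $r<J$, $n\in\mathbb Z$. The total is
\[
\ll e^{O(\sqrt\omega)}\Bigl(\omega^4e^{-\omega/A}
+\sum_{r<J}m_r^4e^{-m_r/2}\Bigr)\Psi(V),
\]
which is at most $\frac12\epsilon\Psi(V)$ for large $\omega$. \qed

\section{Removing the harmonic weights}\label{remove}
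The density theorem of Lau and Wu \cite[Theorem 1]{LW} provides an $\eta>0$ such
that, for all but $O(k^{1/2})$ forms $f\in H_k$, the function $L(s,\sym^2f)$ has
no zero with $\Re s\ge1-\eta$ and $|\Im s|\le k^\eta$. For such a form the
Borel--Carath\'eodory theorem gives $\log L(s,\sym^2f)\ll\log k$ when
$\Re s\geq1-\eta/2$ and $|\Im s|\le k^\eta/2$. Perron's formula then shows that
$L(1,\sym^2f)$ is asymptotic to its Euler product over $p\le\exp(\cL^2)$. The
Euler factor at $p$ is $(1-p^{-2})^{-1}\sigma_p$. Hence by Lemma \ref{Slem},
uniformly for these forms,
\[
S(f)\sim\frac{L(1,\sym^2f)}{\zeta(2)},\qquad
w_fS(f)\sim\frac{12}k\sim\frac1{|H_k|}.
\]
Every form satisfies $w_fS(f)\le k^{-1+o(1)}$, by the lower bound of Hoffstein
and Lockhart \cite{HL} for $L(1,\sym^2f)$. So the exceptional forms have measure
$O(K^{-1/3})$ for both $\bP$ and $\bQ$. In the single family it follows that
\[
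\bP(\mathcal A)=(1+o(1))\bQ(\mathcal A)+O(K^{-1/3})
\]
uniformly over all sets $\mathcal A$.

In the averaged family, $\bP$ gives each form the mass $(32+o(1))/K^2$, and
$\bQ$ gives a non-exceptional form of weight $k$ the mass
$(48+o(1))\Phi(k/K)/(kK\int\Phi)$. For lower bounds take
$\Phi(x)\le x1_{(1,2]}(x)$, and for upper bounds take $\Phi(x)\ge x1_{(1,2]}(x)$,
in each case with $\int\Phi$ arbitrarily close to $\frac32$. We obtain the
corresponding inequality between $\bP$ and $\bQ$, with a constant arbitrarily
close to $1$ and an error $O(K^{-1/3})$.

The right sides of \eqref{lower}--\eqref{tail} are all at least
$(\log K)^{-O(1)}$, so this error is harmless. The estimates which Section 2
deduced for $\bQ$ therefore hold for $\bP$, and Main Theorem \ref{main} and
Theorem \ref{large} are proved.

\end{document}
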